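\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,booktabs,hyperref}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand\lra{\longrightarrow}

\title{The homology of the non-orientable Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the $k$th integral homology group of the Torelli group of a non-orientable surface is finitely generated once the genus is large compared with $k$. Dehn twists act on it unipotently, and rationally it is an algebraic representation. The proof rests on a vanishing theorem for the twisted homology of configuration spaces.

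As an application we determine the stable multiplicity of each irreducible mixed tensor representation in the rational homology, and tabulate some of these multiplicities in degrees up to eight.
\end{abstract}
\maketitle

\section{Introduction}

The mapping class group $\cN_{g,b}$ of the non-orientable surface $N_{g,b}$ of genus $g$ with $b$ boundary components has well understood stable homology. Wahl \cite{Wahl} proved homological stability, the theorem of Galatius, Madsen, Tillmann and Weiss \cite{GMTW} identifies the limit, and Randal-Williams \cite{RW} calculated it at every prime. These results say little about the \emph{Torelli group} $\cI_{g,b}$, the kernel of the action of $\cN_{g,b}$ on $H_1(N_{g,b};\bZ)$, which has infinite index. Hirose and Kobayashi \cite{HK} found normal generators for it. We know of no earlier finiteness result for its homology in large genus, even in degree one.

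For oriented surfaces finite generation was a long-standing problem. It was settled in degree one by Johnson \cite{Johnson}, rationally in degree two by Minahan and Putman \cite{MP}, and recently in all degrees $k\leq g-2$ by Gaifullin \cite{Gaifullin}. We solve the non-orientable problem.

We omit $b$ from the notation when it is $0$, and homology has integral coefficients unless others are shown. Put $V:=H_1(N_g;\bQ)$, and let $SL^{\pm}(V)$ be the group of automorphisms of determinant $\pm1$.

\begin{MainThm}\label{Finite}
For each $k$ there is an integer $g(k)$ such that $H_i(\cI_{g,b};\bZ)$ is a finitely generated abelian group for $i\leq k$, $g\geq g(k)$ and $b\in\{0,1\}$.
\end{MainThm}

\begin{MainThm}\label{Algebraic}
In the same range every Dehn twist acts unipotently on $H_i(\cI_{g,b};\bZ)$, and $\cN_g$ acts on $H_i(\cI_g;\bQ)$ through an algebraic representation of $SL^{\pm}(V)$.
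\end{MainThm}

These theorems allow one to calculate. Write $V^{p,q}:=V^{\otimes p}\otimes (V^\vee)^{\otimes q}$. A \emph{weighted partition} is a partition of $\{1,\dots,p\}\sqcup\{1,\dots,q\}$ together with an integer $n(B)\geq0$ for each block $B$, subject to two conditions:
\begin{enumerate}
\item $n(B)+q(B)$ is odd, where $q(B)$ counts the elements of $B$ in the second set;
\item $n(B)\geq2$ if $|B|=1$.
\end{enumerate}
Its degree is $\sum_B(2n(B)+|B|-2)$. Let $\mathcal{W}^{p,q}$ be the graded rational permutation representation of $\fS_p\times\fS_q$ on the weighted partitions, tensored with the product of the two sign characters.

\begin{MainThm}\label{Multiplicities}
If $g$ is large compared with $k$, $p$ and $q$, then in degrees at most $k$ there is an isomorphism of $\fS_p\times\fS_q$-representations
$$\left[H^*(\cI_g;\bQ)\otimes V^{p,q}\right]^{\cN_g}\cong\bQ[\zeta_1,\zeta_2,\dots,\tau_1,\tau_2,\dots]\otimes\mathcal{W}^{p,q},$$
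where $|\zeta_i|=|\tau_i|=4i$. For $p=q=0$ it is an isomorphism of rings.
\end{MainThm}

The $\zeta_i$ come from $\cN_g$, and the $\tau_i$ transgress to the Borel classes. The theorem determines the multiplicity in $H_k(\cI_g;\bQ)$ of each irreducible summand of $V^{p,q}$. Some values are as follows.

\vspace{0.4cm}
\begin{center}
\begin{tabular}{lcccccccc}
\toprule
Degree $k$ & 1&2&3&4&5&6&7&8\\ \midrule
$\bQ$ &0&0&0&2&0&0&0&5\\
$V$ &0&0&0&0&1&0&0&0\\
$V^\vee$ &0&0&1&0&0&0&3&0\\
$\wedge^2V$ &0&1&0&0&0&3&0&0\\
$\wedge^2V^\vee$ &0&1&0&0&0&4&0&0\\
$\wedge^3V$ &0&0&1&0&0&0&4&0\\
$\wedge^3V^\vee$ &1&0&0&0&4&0&0&0\\ \bottomrule
\end{tabular}
\end{center}
\vspace{0.4cm}

The strategy of proving unipotence first, and deducing finite generation from bounded generation of an arithmetic group, is Gaifullin's. He obtains unipotence from the complex of homologous curves. On a non-orientable surface the action of a Dehn twist on homology depends on both the homology class and the cohomology class of the curve, and we know of no connectivity theorem for curves with both prescribed.

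We therefore prove unipotence differently. If a homology class is supported away from many handles, we can push the feet of those handles around the rest of the surface. A general position argument in the configuration space of the feet (Section \ref{Conf}) produces elements of the annihilator of the class. Varying the handles then forces unipotence (Section \ref{Local}), and Section \ref{Global} reduces the general case to this one. The use of arithmetic symmetry to constrain the support of a module is in the spirit of Dimca--Papadima \cite{DP} and Church--Ershov--Putman \cite{CEP}. The deduction of Theorem \ref{Multiplicities} adapts methods of Looijenga \cite{Looijenga} and Kupers--Randal-Williams \cite{KRW}.

\section{Recollections}

Throughout, $S:=N_{g,1}$, $\Gamma:=\cN_{g,1}$, $\cI:=\cI_{g,1}$ and $H:=H_1(S)\cong\bZ^g$.

\subsection{The action on homology}\label{Action}
The boundary of $S$ represents $2c$ for a primitive class $c\in H$, and $H_1(N_g)=H/2c$. Write $y\cdot y'$ for the mod 2 intersection form, and let $Q$ be the group of automorphisms of $H$ which fix $c$ and preserve this form. For $v\in H$ and $\phi\in H^\vee$ we write $v\phi$ for the endomorphism $y\mapsto\phi(y)v$.

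\begin{defn}
A \emph{pair} is an element $u=(v,\phi)\in H\times H^\vee$ such that $\phi(v)=\phi(c)=0$ and $\phi(y)\equiv v\cdot y \pmod 2$ for all $y$. We put $\bar u:=(v,-\phi)$ and $t_u:=1+v\phi\in Q$.
\end{defn}

A two-sided simple closed curve, once oriented and co-oriented, has a homology class $v$ and a dual cohomology class $\phi$. These form a pair $u$, and the Dehn twist about the curve acts on $H$ as $t_u^{\pm1}$. Other choices of orientations give $-u$ and $\pm\bar u$.

Every automorphism of $H_1(N_g)$ which preserves the mod 2 intersection form is induced by a diffeomorphism \cite{GP}. The elements of $Q$ acting trivially on $H/2c$ form the free abelian group
$$L:=\{1+2c\psi \mid \psi\in H^\vee,\ \psi(c)=0\}.$$
A basis of $L$ is realised by pushing the boundary along the curves through consecutive pairs of crosscaps, and each of these pushes acts on $H$ as a product of two commuting Dehn twists. Thus $\Gamma/\cI=Q$.

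\subsection{Pieces}
A \emph{piece} of genus $n\geq1$ is an embedding into the interior of $S$ of a fixed oriented surface $\Sigma_{n,1}$ of genus $n$ with one boundary component. If $F$ is a disjoint union of pieces then $H=H_1(F)\oplus H_F$, where $H_F$ is the image of $H_1(S\setminus F)$. This summand is the first homology of the non-orientable surface obtained by replacing each piece by a disc. A pair $(v,\phi)$ is \emph{supported off $F$} if $v\in H_F$ and $\phi$ vanishes on $H_1(F)$. For a piece $R$ and $a\in H_1(R)$, let $a^\flat\in H^\vee$ be the intersection pairing $\langle a,-\rangle$ on $H_1(R)$, extended by zero on $H_R$.

Let $\Gamma_F$ be the mapping class group of $S\setminus\mathrm{int}\,F$. It injects into $\Gamma$ \cite{Stukow}. Pieces which are pairwise disjoint up to isotopy have a simultaneous disjoint realisation, unique up to isotopy, so $\Gamma_F$ is the subgroup fixing the isotopy class of each piece of $F$. Put $\cI_F:=\cI\cap\Gamma_F$ and $Q_F:=\Gamma_F/\cI_F$. By Section \ref{Action}, $Q_F$ consists of all elements of $Q$ which fix $H_1(F)$ pointwise and preserve $H_F$. In particular it contains $t_u$ if $u$ is supported off $F$.

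\begin{lem}\label{Shrink}
Let $u$ be a pair. Every piece $R$ of genus $n+2$ contains a piece of genus $n$ off which $u$ is supported.
\end{lem}
\begin{proof}
The component of $v$ in $H_1(R)$ and the vector dual to $\phi|_{H_1(R)}$ lie in a symplectic summand of genus two. The mapping class group of $R$ surjects onto $Sp(H_1(R))$, so the orthogonal complement of this summand is the homology of a piece inside $R$.
\end{proof}

\subsection{Arc systems}
Fix a point of $\partial S$. An \emph{arc system} is a non-empty set of isotopy classes of arcs based at this point, none null-homotopic or parallel to the boundary, which can be drawn with disjoint interiors. It \emph{fills} if it cuts $S$ into polygons. Its \emph{codimension} is the number of arcs which must be added to reach a triangulation. Let $\cP_k$ be the poset of filling systems of codimension at most $k$.

\begin{lem}\label{Spine}
The poset $\cP_k$ is $(k-1)$-connected, and $\Gamma$ acts freely on it. The group $\Gamma$ has a finite classifying space.
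\end{lem}
\begin{proof}
The arc complex of a connected surface with marked points on every boundary component is contractible unless the surface is a disc \cite{Hatcher}, \cite{Wahl}. For an $n$-gon it is an $(n-4)$-sphere. So the poset of systems strictly containing $\alpha$ is contractible if $\alpha$ does not fill, and is a $(j-1)$-sphere if $\alpha$ fills and has codimension $j$. Add the missing systems to $\cP_k$ in decreasing order of size. Up to homotopy this attaches only cells of dimension greater than $k$, and the result is contractible.

In particular the poset of all filling systems is contractible. A mapping class fixing a filling system fixes the polygon adjacent to $\partial S$, hence all the polygons, and is trivial. There are finitely many orbits.
\end{proof}

\subsection{Unipotence and characters}\label{Characters}
An automorphism $x$ is \emph{unipotent on} an element $m$ if $(x-1)^nm=0$ for some $n$. It is \emph{locally unipotent} if this holds for all $m$.

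Let $\Lambda$ be a finitely generated abelian group and $m$ an element of a $\bZ[\Lambda]$-module. A \emph{character of $m$} is a homomorphism $\chi:\Lambda\to\bF^\times$, with $\bF$ a finite field, whose linear extension vanishes on the annihilator of $m$. The ring $\bZ[\Lambda]$ is Jacobson and its maximal ideals have finite residue fields. Hence $x\in\Lambda$ is unipotent on $m$ if and only if $\chi(x)=1$ for every character $\chi$ of $m$.

\subsection{Arithmetic groups}
We use the following known results.

\begin{thm}\label{Arithmetic}
Let $n\geq3$ and let $D\subset SL_n(\bZ)$ be a congruence subgroup.
\begin{enumerate}
\item \cite{CK} There are elementary matrices $e_1,\dots,e_N$ with $SL_n(\bZ)=\langle e_1\rangle\cdots\langle e_N\rangle$.
\item \cite[\S16]{BMS} Every finite-dimensional rational representation of $D$ agrees on a subgroup of finite index with an algebraic representation of $SL_n$.
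\item \cite{Borel}, \cite{LS} For every algebraic representation $W$ of $SL_n$ we have
$$H^*(D;W)\cong E[x_5,x_9,x_{13},\dots]\otimes W^{SL_n}$$
in a range of degrees which is independent of $W$ and tends to infinity with $n$. The exterior generators $x_{4i+1}$ are restricted from $GL_\infty(\bZ)$.
\end{enumerate}
\end{thm}

\section{Twisted homology of configuration spaces}\label{Conf}

Let $\hat S$ be a compact connected non-orientable surface with non-empty boundary, and let $\gamma\subset\hat S$ be a non-separating two-sided simple closed curve. Let $X$ be the space of ordered configurations of $r$ interior points of $\hat S$, each equipped with a frame of its tangent space. It is a connected aspherical manifold.

Take a configuration, and an annulus with core isotopic to $\gamma$ which contains the $i$th point and no other. Rotating the annulus once carries this point and its frame around a loop in $X$. We call such a loop an \emph{orbit of the $i$th point}.

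\begin{prop}\label{Vanishing}
Let $\cM$ be a local system on $X$ such that $\mu-1$ is invertible whenever $\mu$ is the monodromy around an orbit. Then $H_q(X;\cM)=0$ for $q<r/2$.
\end{prop}
\begin{proof}
The surface $\hat S$ is obtained from a neighbourhood of $\gamma$ by attaching 1-handles. Removing their cocore arcs from the interior of $\hat S$ leaves an open annulus $\mathbb{A}\cong S^1\times\bR$ with core $\gamma$. Call the circles $S^1\times\{s\}$ \emph{levels}. Let $X_i\subset X$ be the open set of configurations in which the $i$th point lies in $\mathbb{A}$ and no other point lies on its level.

Let $J\subset\{1,\dots,r\}$ be non-empty, and choose $i\in J$. Rotating the $i$th point along its level is a free circle action on $\bigcap_{j\in J}X_j$. Its orbits are orbits of the $i$th point, so they have no homology with coefficients in $\cM$. By the Serre spectral sequence $\bigcap_{j\in J}X_j$ has none either. By Mayer--Vietoris the same holds for $X':=\bigcup_iX_i$.

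In a configuration outside $X'$, each point either lies on a cocore arc or shares its level with another point. Each point on an arc imposes one condition. A set of $s\geq2$ points on one level imposes $s-1\geq s/2$ conditions. So $X\setminus X'$ lies in a finite union of submanifolds of codimension at least $r/2$. By general position $H_q(X';\cM)\to H_q(X;\cM)$ is onto for $q<r/2$.
\end{proof}

\section{Homology classes supported off a piece}\label{Local}

Fix $k$ and put $r:=2k+1$. If $R$ is a piece, $w=(v,\phi)$ is a pair supported off $R$, and $a\in H_1(R)$, define
$$x(w,a):=1+a\phi+va^\flat .$$
It fixes $c$ and preserves the mod 2 form, so it lies in $Q$. For an isotropic direct summand $A\subset H_1(R)$ with basis $(a_i)$, let $Z(A)$ be the group of elements of $Q$ of the form $1+\sum n_{ij}a_ia_j^\flat$. Such an element lies in $Q$ exactly when $(n_{ij})$ is symmetric mod 2. It lies in $Sp(H_1(R))$ when $(n_{ij})$ is symmetric.

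\begin{lem}\label{Annihilator}
Let $F$ be a disjoint union of pieces and $R$ a further piece, disjoint from $F$. Let $w$ be the pair of a non-separating two-sided curve $\gamma$ disjoint from $F\sqcup R$, and let $a_1,\dots,a_r$ be a basis of an isotropic direct summand $A\subset H_1(R)$. For $q\leq k$, every class $m$ in the image of
$$H_q(\cI_{F\sqcup R})\lra H_q(\cI_F)$$
is annihilated by a product of elements of the form
\begin{equation}\label{Factors}
x(w',a_i)z-1,\qquad w'\in\{\pm w,\pm\bar w\},\quad 1\leq i\leq r,\quad z\in Z(A).
\end{equation}
\end{lem}
\begin{proof}
We first set up a coefficient module. Let $A^\circ:=\bigcap_i\ker a_i^\flat$. Let $U\subset Q_F$ be the group of elements which preserve the flag $A\subset A^\circ\subset H$ and act trivially on its three subquotients. The subgroup $Z(A)$ is central in $U$ and contains the commutator subgroup. So $Z(A)$ and the $x(w',a_i)$ generate a normal subgroup $\Lambda'$ of $U$, which is abelian as $\phi(v)=0$. The multiplicative set $\Omega\subset\bZ[\Lambda']$ generated by the elements \eqref{Factors} is invariant under conjugation by $U$. Hence its elements act invertibly on the left $U$-module
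$$\cM:=\bZ[U]\otimes_{\bZ[\Lambda']}\Omega^{-1}\bZ[\Lambda'].$$
Let $\widetilde U\subset\Gamma_F$ be the preimage of $U$. Shapiro's lemma and the flatness of localisation give $H_q(\widetilde U;\cM)\cong\Omega^{-1}H_q(\cI_F)$. We must show that $m$ vanishes in this group.

Represent the $a_i$ by disjoint curves in $R$ with connected complement. Put $S_0:=S\setminus\mathrm{int}(F\sqcup R)$. Let $S^+$ be the union of $S_0$ with a planar surface in $R$ bounded by $\partial R$, the curves $a_i$, and one further curve. Gluing discs to the $a_i$ turns $S^+$ into a surface $\hat S$, which is $S_0$ with a collar attached. Let $X$ be the space of $r$ framed points in $\hat S$. The components of the diffeomorphism group of $\hat S$ relative to its boundary are contractible \cite{Gramain}. So there is a Birman exact sequence, split by the inclusion $S_0\subset S^+$, and it identifies the mapping class group of $S^+$ with $\pi_1(X)\rtimes\Gamma_{F\sqcup R}$.

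An element of $\pi_1(X)$ fixes the curves $a_i$, and becomes isotopic to the identity when $S$ is cut along these curves and capped with discs. So it acts trivially on $A$, on $H/A^\circ$ and on $A^\circ/A$. The inclusion $\cI_{F\sqcup R}\to\widetilde U$ therefore factors through
$$G':=\pi_1(X)\rtimes\cI_{F\sqcup R}.$$

We now find the monodromy around an orbit of the $i$th point. Joined to the basepoint by any path, the orbit gives the mapping class $T_{\gamma_1}T_{\gamma_2}^{-1}T_{a_i}^n$ for some $n$. Here $\gamma_1$, $\gamma_2$ and $a_i$ bound a pair of pants in $S^+$, and $\gamma_1$, $\gamma_2$ are isotopic to $\gamma$ in $\hat S$. Orient and co-orient them like $\gamma$, and let $(v_1,\phi_1)$ and $(v_2,\phi_2)$ be their pairs. Writing $w=(v,\phi)$, we have
$$v_1\in v+A,\qquad \phi_1\in\phi+A^\flat,\qquad v_2=v_1\pm a_i,\qquad\phi_2=\phi_1\pm a_i^\flat .$$
The first two statements hold because $\gamma_1$ and $\gamma$ are isotopic in the cut and capped surface. The last two come from the pair of pants, and their signs may be independent. The mapping class thus acts on $H$ as
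$$1\pm(v_1\phi_1-v_2\phi_2)\pm n\,a_ia_i^\flat=x(w',a_i)z$$
for some $w'\in\{\pm w,\pm\bar w\}$ and $z\in Z(A)$.

Proposition \ref{Vanishing} now gives $H_q(\pi_1(X);\cM)=0$ for $q\leq k$. By the Hochschild--Serre spectral sequence $H_q(G';\cM)=0$ for $q\leq k$. The image of $m$ in $H_q(\widetilde U;\cM)$ comes from this group, so it is zero.
\end{proof}

Two features of \eqref{Factors} arise because a foot can return with its orientation reversed: both $w$ and $\bar w$ occur, and $z$ need not be symplectic. The next proof removes them by varying $A$ and $\gamma$.

\begin{prop}\label{Key}
Let $F$ be a disjoint union of pieces and $R$ a further piece of genus $4k+5$, disjoint from $F$. Let $u$ be a pair supported off $F\sqcup R$. For $q\leq k$, the element $t_u$ is unipotent on every class $m$ in the image of $H_q(\cI_{F\sqcup R})\to H_q(\cI_F)$.
\end{prop}
\begin{proof}
Mapping classes supported in $R$ commute with $\cI_{F\sqcup R}$, so
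\begin{equation}\label{SpFixes}
Sp(H_1(R))\text{ fixes }m.
\end{equation}
Choose disjoint pieces $R_1,R_2,R_3$ in $R$, of genus $2r+1$, $1$ and $1$. For $j=2,3$ choose a basis $f_j,f_j'$ of $H_1(R_j)$ with $\langle f_j',f_j\rangle=1$, and let $u_j:=(f_j,f_j^\flat)$. This is the pair of a non-separating curve in $R_j$.

Call a pair \emph{geometric} if it is the pair of a non-separating two-sided curve disjoint from $F\sqcup R_1$. If $w$ is a pair supported off $F\sqcup R_1\sqcup R_j$, then $x(w,f_j')$ lies in $Q_{F\sqcup R_1}$ and carries $u_j$ to $w+u_j$. Hence
\begin{equation}\label{Geometric}
w+u_j\text{ is geometric.}
\end{equation}

Let $\Lambda_0\subset H\times H^\vee$ be generated by $u,\bar u,u_2,\bar u_2,u_3,\bar u_3$. We have $\phi(v')=0$ for any two elements $(v,\phi)$ and $(v',\phi')$ of $\Lambda_0$, so all its elements are pairs. Fix a Lagrangian summand $A\subset H_1(R_1)$. Then $x(w,a)$ is bimultiplicative on $\Lambda_0\times A$, and these elements together with $Z(A)$ generate a finitely generated abelian group $\Lambda\subset Q_F$. Let $\chi:\Lambda\to\bF^\times$ be a character of $m$, and define the subgroup
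$$K:=\{w\in\Lambda_0\mid\chi(x(w,a))=1\text{ for all }a\in A\}.$$

\emph{Step 1: if $w\in\Lambda_0$ is geometric, then $w\in K$ or $\bar w\in K$.}
Suppose not. Then $\chi_+(a):=\chi(x(w,a))$ and $\chi_-(a):=\chi(x(\bar w,a))$ are non-trivial characters of $A$. A group is not the union of two proper subgroups, so there is an $a_1\in A$ with $\chi_+(a_1)\neq1$ and $\chi_-(a_1)\neq1$. We may take $a_1$ to be primitive.

By \eqref{SpFixes}, $\chi$ is trivial on the symmetric elements of $Z(A)$. So $\omega(a,a'):=\chi(1+2aa'^\flat)$ is an alternating form on $A$. For a direct summand $A'\subset A$, the group $Z(A')$ is generated by its symmetric elements and the $1+2aa'^\flat$ with $a,a'\in A'$. Thus $\chi$ is trivial on $Z(A')$ if $\omega$ is trivial on $A'$.

As $\bF^\times$ is cyclic, we may lift $\chi_+$, $\chi_-$ and $\omega$ to $\bZ$-valued forms. Choose $e_2,\dots,e_r$ in turn. Each $e_j$ is to be a primitive vector in a complement to the span of $a_1,e_2,\dots,e_{j-1}$, orthogonal to these vectors under the lift of $\omega$, and killed by the lifts of $\chi_\pm$. This imposes at most $r+1$ linear conditions on a lattice of rank at least $r+2$, so it is possible. Put $a_j:=a_1+e_j$.

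Now $a_1,\dots,a_r$ is a basis of a direct summand $A'$, the character $\chi$ is trivial on $Z(A')$, and $\chi_\pm(a_j)\neq1$ for every $j$. So $\chi$ vanishes on none of the elements \eqref{Factors} formed from $w$ and this basis. By Lemma \ref{Annihilator}, applied to the piece $R_1$, a product of these elements annihilates $m$. This is a contradiction.

\emph{Step 2: $u\in K$.}
For $j=2,3$ the elements $x(u_j,a)$ lie in $Sp(H_1(R))$, so $u_2,u_3\in K$ by \eqref{SpFixes}. The pair $u_2+\bar u_3$ is geometric by \eqref{Geometric}, so Step 1 shows that $\bar u_3\in K$ or $\bar u_2\in K$. By symmetry we may assume that $\bar u_2\in K$.

Let $\Lambda_1$ be generated by $u$ and $\bar u$. For $w\in\Lambda_1$, Step 1 applied to $w+u_2$ shows that $w\in K$ or $\bar w\in K$. So $\Lambda_1$ is the union of the subgroups $\Lambda_1\cap K$ and $\Lambda_1\cap\bar K$, and equals one of them. Since $\bar\Lambda_1=\Lambda_1$, in both cases $\Lambda_1\subset K$.

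This holds for every character $\chi$ of $m$ and every Lagrangian $A$. By Section \ref{Characters}, $x(u,a)$ is unipotent on $m$ for every $a\in H_1(R_1)$.

\emph{Step 3: $t:=t_u$ is unipotent on $m$.}
Choose $a,b\in H_1(R_1)$ with $\langle a,b\rangle=1$, and put $x:=x(u,a)$, $y:=x(u,b)$ and $x':=x(u,a+b)$. Multiplying out shows that $t$ commutes with all three, and that
\begin{equation}\label{Heisenberg}
xy=t^2yx,\qquad x^ny^n=x'^nt^{n^2}\quad(n\in\bZ).
\end{equation}
Let $M$ be the module generated by $m$ over the group $\langle x,y,t\rangle$. Choose $n_0$ with $(x-1)^{n_0}m=(y-1)^{n_0}m=0$. By the first relation in \eqref{Heisenberg}, $M$ is generated over $\bZ[t^{\pm1}]$ by the finitely many elements $x^iy^jm$ with $0\leq i,j<n_0$.

Suppose that $t$ is not unipotent on $m$. By Nakayama's lemma and the Jacobson property there is a maximal ideal $\mathfrak{p}\subset\bZ[t^{\pm1}]$ with $t-1\notin\mathfrak{p}$ and $M/\mathfrak{p}M\neq0$. The image $\bar m$ of $m$ in this quotient is non-zero. Let $n$ be a large power of the residue characteristic. Then $x^n$, $y^n$ and $x'^n$ fix $\bar m$, since $x$, $y$ and $x'$ are unipotent on it. By \eqref{Heisenberg}, $t^{n^2}$ fixes $\bar m$ as well. So $(t-1)^{n^2}\in\mathfrak{p}$, a contradiction.
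\end{proof}

\section{The homology of $\cI_{g,b}$}\label{Global}

Fix a pair $u$ with $t:=t_u\neq1$, and let $G\subset\Gamma$ be the preimage of $\langle t\rangle$. Let $W(n)$ be the semi-simplicial set whose $p$-simplices are the ordered $(p+1)$-tuples of isotopy classes of disjoint pieces of genus $n$ off which $u$ is supported. The group $G$ fixes $u$, so it acts on $W(n)$. We do not need to know that $W(n)$ is highly connected, as the following suffices.

\begin{lem}\label{Map}
If $g$ is larger than a bound depending only on $k$ and $n$, there is a $G$-equivariant map $|\cP_k|\to|W(n)|$.
\end{lem}
\begin{proof}
For a set $B$ of disjoint arcs, let $S(B)$ be a regular neighbourhood of $\partial S\cup B$ together with all the discs in its complement. For each $\alpha\in\cP_k$ we will choose, equivariantly, a subset $B_\alpha\subset\alpha$ and a vertex $R_\alpha\subset S(B_\alpha)$ of $W(n)$ such that
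\begin{enumerate}
\item $|B_\alpha|$ is bounded in terms of $n$ and the codimension of $\alpha$;
\item $R_\alpha$ is disjoint from $R_{\alpha'}$, up to isotopy, whenever $\alpha'\supsetneq\alpha$.
\end{enumerate}
Sending a chain $\alpha_0\subsetneq\dots\subsetneq\alpha_p$ to $(R_{\alpha_0},\dots,R_{\alpha_p})$ then defines the map. We use induction on the codimension $j$. As $G$ acts freely, it is enough to treat one system in each orbit.

The non-triangular polygons of $\alpha$ have at most $4j$ sides in total, and every $\alpha'\supsetneq\alpha$ is obtained by adding diagonals to them. So the number of such $\alpha'$ is bounded in terms of $j$. Let $B\subset\alpha$ consist of the sides of these polygons and the arcs of $\alpha$ which lie in some $B_{\alpha'}$. Then $|B|$ is bounded in terms of $n$ and $j$, and $S(B)$ contains every $S(B_{\alpha'})$ up to isotopy.

Put $\rho:=2|B|+(|B|+1)(2n+5)$, and suppose that $g\geq\rho$. The arcs of $\alpha$ span $H_1(S;\bF_2)$, on which the intersection form is non-degenerate. A subset spanning a proper non-degenerate subspace can be enlarged by one or two arcs so as to span a larger one. Hence we can add at most $\rho+1$ arcs to $B$ to obtain a set $B_\alpha$ such that the mod 2 intersection form of $S(B_\alpha)$ has rank at least $\rho$.

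Cutting along an arc lowers this rank by at most two, and adds at most one component. So when $S(B_\alpha)$ is cut along $B$, some component has a form of rank at least $2n+5$. This component contains a piece of genus $n+2$ disjoint from $S(B)$. Lemma \ref{Shrink} provides $R_\alpha$ inside it.
\end{proof}

\begin{thm}\label{Unipotent}
For each $k$ there is an integer $g(k)\geq4$ such that, for $g\geq g(k)$, every pair $u$ and every $q\leq k$, the element $t_u$ is locally unipotent on $H_q(\cI)$.
\end{thm}
\begin{proof}
Consider the $G$-module $\cM:=\bZ[t^{\pm1},(t-1)^{-1}]$. By Shapiro's lemma $H_q(G;\cM)=H_q(\cI)[(t-1)^{-1}]$, and we must show that this vanishes.

Let $\sigma$ be a simplex of $W(n)$, with pieces $F_\sigma$. Its stabiliser $G_\sigma=G\cap\Gamma_{F_\sigma}$ surjects onto $\langle t\rangle$. So the skeletal spectral sequence for the equivariant homology $H_*^G(W(n);\cM)$ has
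$$E^1_{p,q}=\bigoplus_{\sigma\in W(n)_p/G}H_q(G_\sigma;\cM)=\bigoplus_{\sigma\in W(n)_p/G}H_q(\cI_{F_\sigma})[(t-1)^{-1}].$$

Put $h:=4k+5$, and fix an embedding $\Sigma_{n,1}\sqcup\Sigma_{h,1}\to\Sigma_{n+h,1}$. Restricting pieces to $\Sigma_{n,1}$ defines a $G$-map $W(n+h)\to W(n)$. If it sends $\sigma$ to $\sigma'$, then $F_\sigma$ contains $F_{\sigma'}\sqcup R$ for some piece $R$ of genus $h$. Thus $\cI_{F_\sigma}\subset\cI_{F_{\sigma'}\sqcup R}\subset\cI_{F_{\sigma'}}$. By Proposition \ref{Key} the map is zero on $E^1_{p,q}$ for $q\leq k$. It therefore strictly lowers the skeletal filtration on $H^G_q(-;\cM)$ for $q\leq k$, and a composition of $k+1$ such maps is zero in these degrees.

For $g$ large, independently of $u$, Lemma \ref{Map} gives $G$-maps
$$|\cP_k|\lra|W((k+2)h)|\lra\cdots\lra|W(2h)|\lra|W(h)|\lra * .$$
So $H_q^G(\cP_k;\cM)\to H_q(G;\cM)$ is zero for $q\leq k$. It is also onto, because $\cP_k$ is $(k-1)$-connected.
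\end{proof}

\begin{proof}[Proof of Theorem \ref{Finite}, and of the first part of Theorem \ref{Algebraic}]
Let $g\geq g(k)$ and $i\leq k$. We begin with $b=1$, and put $M:=H_i(\cI)$.

Let $\hat Q\cong\bZ^{g-1}\rtimes GL_{g-1}(\bZ)$ be the stabiliser of $c$ in $GL(H)$. Its level 2 subgroup is normal, has finite index, and lies in $Q$. By Theorem \ref{Arithmetic} (1), $\hat Q$ is the product of a finite set and finitely many cyclic groups $\langle e\rangle$, where $e=1+v\phi$ with $\phi(v)=\phi(c)=0$. Every conjugate of $e^4$ in $\hat Q$ has the form $1+(2v')(2\phi')$, where $(2v',2\phi')$ is a pair. By Theorem \ref{Unipotent}, $e^4$ is locally unipotent on $\mathrm{Ind}_Q^{\hat Q}M$. So the $\langle e\rangle$-orbit of a finitely generated subgroup of this module generates a finitely generated subgroup. Applying this to each cyclic factor in turn gives the same statement for $\hat Q$. Hence every finitely generated $\bZ[Q]$-submodule of $M$ is finitely generated over $\bZ$.

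It remains to see that $M$ is finitely generated over $\bZ[Q]$. By Lemma \ref{Spine}, $H_*(\cI)$ is the homology of a complex of finitely generated free $\bZ[Q]$-modules. By induction on $i$, the groups $H_j(\cI)$ with $j<i$ are finitely generated over $\bZ$. The arithmetic group $Q$ is of type $FP_\infty$, so these groups are $\bZ[Q]$-modules of type $FP_\infty$. The two-out-of-three property for such modules now shows, degree by degree, that the cycles of the complex are of type $FP_\infty$ in degrees up to $i$. So $M$ is finitely generated. Dehn twists act on it unipotently by Theorem \ref{Unipotent}.

Now let $b=0$. Fix a Dehn twist of $N_g$, and lift it to a Dehn twist $T\in\Gamma$. Let $\mathcal{C}$ be the class of finitely generated abelian groups with a unipotent action of $T$. It is closed under subquotients, extensions, $\otimes$ and $\mathrm{Tor}$. Let $\cI'\subset\Gamma$ be the preimage of $\cI_g$. There are extensions
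$$1\lra\cI\lra\cI'\lra L\lra1,\qquad 1\lra\pi_1(\mathrm{Fr})\lra\cI'\lra\cI_g\lra1 .$$
Here $\mathrm{Fr}$ is the orthonormal frame bundle of $N_g$. It is the unit tangent bundle of the orientation cover $\widetilde N$, a closed aspherical 3-manifold.

The abelian group $L$ is generated by products of two commuting Dehn twists, so it acts nilpotently on $H_j(\cI)$ for $j\leq k$. As $L\in\mathcal{C}$, the spectral sequence of the first extension shows that $H_j(\cI')\in\mathcal{C}$ for $j\leq k$.

We have $H_1(\widetilde N;\bQ)\cong V\oplus V^\vee$. By the Gysin sequence, the homology groups of $\mathrm{Fr}$ lie in $\mathcal{C}$ and $\cI_g$ acts nilpotently on them. Suppose that $H_j(\cI_g)\in\mathcal{C}$ for $j<i$. Then $E^2_{j,l}\in\mathcal{C}$ for $j<i$ in the spectral sequence of the second extension. Since $E^\infty_{i,0}\in\mathcal{C}$, it follows that $H_i(\cI_g)=E^2_{i,0}\in\mathcal{C}$.
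\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{Algebraic}]
Put $\Delta:=\cN_g/\cI_g$, and let $\rho$ be its representation on the finite-dimensional space $H_i(\cI_g;\bQ)$. The subgroup of $\Delta$ acting trivially on $H_1(N_g;\bF_2)$ has finite index, and maps isomorphically onto the level 2 subgroup of $GL(H/c)$. By Theorem \ref{Arithmetic} (2), $\rho$ agrees on a subgroup of finite index with an algebraic representation $\rho_a$ of $SL(V)$.

Let $\Delta^+\subset\Delta$ be the subgroup of determinant one. By Zariski density, $\rho_f(\delta):=\rho(\delta)\rho_a(\delta)^{-1}$ commutes with the image of $\rho_a$ for all $\delta\in\Delta^+$. So $\rho_f$ is a representation of $\Delta^+$ with finite image. For a Dehn twist $T$, the operators $\rho(T)$ and $\rho_a(T)$ are unipotent and commute. Thus $\rho_f(T)$ is unipotent of finite order, and so trivial.

Dehn twists generate a subgroup of index two in $\cN_g$ \cite{Lickorish}, so they generate $\Delta^+$. Hence $\rho=\rho_a$ on $\Delta^+$. By Zariski density again, $\rho$ extends to $SL^\pm(V)$.
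\end{proof}

\section{Stable multiplicities in the rational homology}

In this section cohomology is rational. All statements are made in a fixed range of degrees, with $g$ sufficiently large. By \cite{Wahl} and \cite{GMTW}, the maps $\cN_{g,s}\to\cN_g$ are then cohomology isomorphisms, and $H^*(\cN_g)=\bQ[\zeta]:=\bQ[\zeta_1,\zeta_2,\dots]$. We first calculate twisted cohomology, following Looijenga \cite{Looijenga}.

\begin{prop}\label{Twisted}
There is an isomorphism $H^*(\cN_g;V^{p,q})\cong\bQ[\zeta]\otimes\mathcal{W}^{p,q}$ of $\fS_p\times\fS_q$-representations.
\end{prop}
\begin{proof}
Let $\widetilde E\to B\cN_g$ be the fibrewise orientation cover of the universal surface bundle. It is an oriented surface bundle with an orientation-reversing involution. Its $(p+q)$-fold fibre product $\widetilde E^{p+q}$ has an action of $\{\pm1\}\wr\fS_{p+q}$. Let $D^{p,q}\subset H^*(\widetilde E^{p+q})$ be the part on which the first $p$ involutions act by $-1$ and the last $q$ by $+1$. We calculate it in two ways.

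The Euler characteristic of $\widetilde N$ is non-zero, so the Euler class and fibre integration split the derived direct image of $\bQ$ along $\widetilde E\to B\cN_g$ into its cohomology sheaves. The $+1$ eigenspace consists of $\bQ$ in degree 0 and $V^\vee$ in degree 1. The $-1$ eigenspace consists of $V$ in degree 1 and $\bQ$ in degree 2. Let $C^{p,q}$ be $H^*(\cN_g;V^{p,q})$, shifted up by $p+q$ and tensored with the sign characters. The K\"unneth theorem gives
\begin{equation}\label{Kunneth}
D^{p,q}\cong\bigoplus_{I\subset\{1,\dots,p\},\ J\subset\{1,\dots,q\}}C^{|I|,|J|}\,[\,2(p-|I|)\,],
\end{equation}
where $[d]$ raises degrees by $d$.

Next, stratify $\widetilde E^{p+q}$ according to which points are equal and which are exchanged by the involution. The strata are indexed by partitions, together with a choice of relative signs in each block. A stratum with $s$ blocks is the moduli space of surfaces with $s$ distinct, locally oriented points. It fibres over $BSO_2^s$ with fibre $B\cN_{g,s}$, so by stability its cohomology is $\bQ[\zeta][e_1,\dots,e_s]$, where the $e_i$ are the Euler classes at the points. These rings are evenly graded and the normal bundles are oriented of even rank, so the Gysin sequences of the stratification are short exact.

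A block $B$ therefore contributes the classes $e^n$, for $n\geq0$, multiplied by a Thom class of degree $2|B|-2$. The diagonal involution of the block acts on this product by $(-1)^{n+|B|-1}$. Summing over relative signs induces this character up to $\{\pm1\}^B$. The character defining $D^{p,q}$ occurs in the result once if $n+q(B)$ is odd, and otherwise not at all. So $D^{p,q}$ is $\bQ[\zeta]$ tensored with the permutation representation on partitions with weights $n(B)$ such that $n(B)+q(B)$ is odd. Here a block has degree $2n(B)+2|B|-2$.

The singleton blocks with $n(B)<2$ are those in the first set with $n(B)=1$, of degree 2, and those in the second set with $n(B)=0$, of degree 0. Separating them off gives a decomposition of the same shape as \eqref{Kunneth}, in which $C^{|I|,|J|}$ is replaced by $\bQ[\zeta]$ tensored with the permutation representation on the weighted partitions of $I\sqcup J$. The proposition follows by induction on $p+q$, after undoing the shift and the sign.
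\end{proof}

\begin{proof}[Proof of Theorem \ref{Multiplicities}]
Let $\Delta=\cN_g/\cI_g$ as before. The map from $\Delta^+$ to $SL(H/c)$ has finite kernel, and its image is a congruence subgroup. By Theorem \ref{Arithmetic} (3),
$$H^*(\Delta;W)\cong E[x_5,x_9,\dots]\otimes W^\Delta$$
for every algebraic representation $W$ of $SL^\pm(V)$. Let $Y$ be the homotopy fibre of the map
$$B\Delta\lra\prod_{i\geq1,\ 4i+1\leq k+2}K(\bQ,4i+1)$$
given by the classes $x_{4i+1}$. Then $\pi_1(Y)=\Delta$. The fibre of $Y\to B\Delta$ has polynomial cohomology, on classes $\tau_i$ which transgress to the $x_{4i+1}$. So in our range the Serre spectral sequence is a Koszul complex. It shows that $H^0(Y;W)=W^\Delta$, and that $H^j(Y;W)=0$ for $0<j\leq k+1$.

Let $Y'$ be the homotopy pullback of $B\cN_g\to B\Delta\leftarrow Y$. The fibre of $Y'\to Y$ is $B\cI_g$. By Theorems \ref{Finite} and \ref{Algebraic}, $H^j(\cI_g)\otimes V^{p,q}$ is an algebraic representation for $j\leq k$. Hence, in degrees at most $k$,
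$$H^*(Y';V^{p,q})\cong\left[H^*(\cI_g)\otimes V^{p,q}\right]^{\cN_g}.$$
On the other hand the $x_{4i+1}$ vanish on $B\cN_g$, whose cohomology is evenly graded. So $Y'\simeq B\cN_g\times\prod_iK(\bQ,4i)$, and
$$H^*(Y';V^{p,q})\cong H^*(\cN_g;V^{p,q})\otimes\bQ[\tau_1,\tau_2,\dots].$$
Both isomorphisms are multiplicative when $p=q=0$. Proposition \ref{Twisted} completes the proof.
\end{proof}

\subsection{Remarks on the scope of the results}
The bound $g(k)$ can be read off from the proof of Lemma \ref{Map}. It grows very quickly, whereas the range in the oriented case \cite{Gaifullin} is linear. Theorem \ref{Multiplicities} treats each representation separately: we have not excluded further summands of $H_k(\cI_g;\bQ)$ which occur in $V^{p,q}$ only for $p+q$ growing with $g$. Finally, our arguments are homological, and do not decide whether the group $\cI_g$ is itself finitely generated.

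\end{document}
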